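\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{MainThm}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{Khovanov-Floer theories and cubic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the knot homologies obtained by adding higher differentials to the Khovanov complex in characteristic two, when the new terms are given by local rules and are homogeneous for the $\delta$-grading. Every such theory determines a Weierstrass cubic. If the cubic has a cusp, the theory computes Khovanov homology. If it has a node, the theory computes Szab\'o's geometric homology. If it is smooth, the theory computes a thin group whose dimension is twice the determinant.
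\end{abstract}
\maketitle

\section{Introduction}

Khovanov homology is the second page of many spectral sequences. Their targets include the Heegaard, monopole and plane Floer homologies of branched double covers \cite{OS,Bloom,Daemi}, singular instanton homology \cite{KM}, and Szab\'o's combinatorial theory $\Sz$ \cite{Szabo}. Each keeps Khovanov's maps on the edges of the cube of resolutions and adds new maps along the diagonals.

Baldwin, Hedden and Lobb \cite{BHL} abstracted this pattern in their definition of a \emph{Khovanov-Floer theory}, and Saltz \cite{Saltz} gave a chain-level version. Both papers use axioms to study invariance and functoriality. Saltz also names a further goal: a classification of these theories, comparable to the Eilenberg--Steenrod theorem or to Khovanov's description of the link homologies coming from rank two Frobenius algebras \cite{KhFrob}. Khovanov's result tells us what can be put on the edges of the cube. It says nothing about the diagonals.

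We classify the homologies that arise when the diagonal maps are local and graded. A face of the cube is described by a \emph{configuration} of circles and surgery arcs. A \emph{local Khovanov-Floer theory} assigns a map to each configuration. The map must ignore circles which meet no arc, vanish when the rest is disconnected, and lower the grading $\delta=q-2h$ by two (Definition \ref{def:local}). These are some of the rules which Szab\'o observed for his own maps. We place no restriction on which connected configurations contribute, and we do not assume Reidemeister invariance.

Write $V$ for the Khovanov homology of the unknot.

\begin{MainThm}\label{thm:main}
A local Khovanov-Floer theory $\K$ over a field $k$ of characteristic two determines a Weierstrass cubic $E$ over $k$. For every diagram $D$ of a knot $J$, the $\delta$-graded homology of $\K(D)$ is as follows.
\begin{enumerate}
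\item If $E$ is cuspidal, then $H(\K(D))\cong\Kh(J;k)$.
\item If $E$ is nodal, then $H(\K(D))\cong\Sz(J)\otimes k$.
\item If $E$ is smooth, then $H(\K(D))\cong V\otimes k^{\det J}$, with the second factor in a single grading.
\end{enumerate}
\end{MainThm}

Combined with a computation of Seed \cite{Seed}, this shows that a single knot plays the role of the dimension axiom.

\begin{MainThm}\label{thm:dimension}
The homology of a local Khovanov-Floer theory on the torus knot $T(3,7)$ has dimension $18$, $6$ or $2$. This number determines the $\delta$-graded homology of every knot.
\end{MainThm}

In particular, Szab\'o homology of knots has a characterization which does not mention his five families of configurations.

The proof starts by showing that every local theory has a version with twisted coefficients, in which the twisting parameters add according to a formal group law. For a knot, twisting does not change the homology, and generic twisting collapses the cube onto its spanning trees. The coefficients of the resulting differential are controlled by a single function of three variables. The equation $\partial^2=0$ becomes a three-term identity for that function, and from this identity we recover the cubic.

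Several of these steps have precedents. For Khovanov homology itself, the twisted spanning tree complex is due to Roberts \cite{Roberts}, and its agreement with the untwisted theory for knots is due to Jaeger \cite{Jaeger}. Spanning tree complexes with multiplicative weights appear in the work of Baldwin and Levine \cite{BL}, and in the construction of Baldwin, Ozsv\'ath and Szab\'o studied by Kriz and Kriz \cite{KK}. Our three-term identity is a form of Fay's identity, which Polishchuk \cite{Pol} related to $A_\infty$ relations on cubic curves. Lekili and Perutz \cite{LP} showed that Weierstrass cubics classify the $A_\infty$ structures on the algebra of two curves meeting once on a torus, and their theorem suggested ours. We recover the curve by the Burchnall--Chaundy--Krichever method \cite{Kr}.

\subsection{Future directions}

Theorem \ref{thm:main} has three limitations. First, the cuspidal and nodal cases occur, but we do not construct a local theory with a smooth cubic. Second, we classify the homology of knots, and not the intermediate pages or the homology of links. Third, the analytic theories listed above are not known to be local and graded in our strict sense, so the theorem does not apply to them directly. It would be interesting to weaken the axioms to hold only up to coherent homotopy.

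\subsection{Organization and conventions}

Section \ref{sec:local} defines local theories. Section \ref{sec:weights} introduces twisted coefficients, and Section \ref{sec:trees} passes to spanning trees. In Section \ref{sec:cubic} we construct the cubic and show that it determines the homology. Section \ref{sec:examples} treats the three kinds of cubic.

The field $k$ has characteristic two. The letter $R$ denotes a ring of formal power series over $k$ in finitely many variables, and $\m$ is its maximal ideal. Diagrams lie on an oriented sphere and carry a checkerboard shading.

\section{Local Khovanov-Floer theories}\label{sec:local}

Let $V$ have basis $1,x$, with $\gr(1)=1$ and $\gr(x)=-1$. A collection of circles is assigned a tensor product of copies of $V$, one for each circle.

A \emph{configuration} $C$ is a set of disjoint circles in $S^2$ together with $n\ge1$ disjoint oriented arcs, which meet the circles exactly in their endpoints. Let $V_0(C)$ be the vector space of the circles, and let $V_1(C)$ be the vector space of the circles obtained by surgery along all the arcs. A circle is \emph{passive} if it meets no arc. For a set $U$ of arcs, write $C_U$ for the configuration which keeps only the arcs in $U$. Write $C^U$ for the result of surgery along $U$, equipped with the remaining arcs.

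\begin{Def}\label{def:local}
A \emph{local Khovanov-Floer theory} assigns to each configuration a linear map $F_C\colon V_0(C)\to V_1(C)$, subject to the following conditions.
\begin{enumerate}
\item\label{ax:nat} $F_C$ is invariant under orientation-preserving diffeomorphisms of $S^2$.
\item\label{ax:ext} $F_C$ is the tensor product of the identity on the passive circles with the map of the configuration obtained by deleting them.
\item\label{ax:disc} $F_C=0$ if the union of the arcs and the non-passive circles is disconnected.
\item\label{ax:gr} $F_C$ raises $\gr$ by $n-2$.
\item\label{ax:kh} If $n=1$, then $F_C$ is Khovanov's merge or split map for $k[x]/(x^2)$.
\item\label{ax:dd} $\sum_U F_{C^U}\circ F_{C_U}=0$, where $U$ runs over the nonempty proper sets of arcs.
\end{enumerate}
\end{Def}

Let $D$ be a link diagram, and orient the surgery arc at each crossing. Two resolutions $I<I'$ determine a configuration $C(I,I')$. The complex $\K(D)$ is the vector space of the Khovanov complex with differential $\sum_{I<I'}F_{C(I,I')}$. This differential has degree $-2$ for the grading
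\[
\delta=\gr-|I|+n_+ ,
\]
where $n_+$ counts the positive crossings. The filtration by $|I|$ gives a spectral sequence from Khovanov homology to $H(\K(D))$. We call a map between two such cubes \emph{triangular} if it sends the summand at $I$ into the summands at $I'\ge I$.

The Khovanov complex is the local theory with $F_C=0$ for $n\geq2$. Szab\'o's maps form a local theory by \cite{Szabo}.

\begin{Rem}
Suppose that Condition \ref{ax:gr} is weakened to say that $F_C$ raises $\gr$ by at most $n-2$. The parts of top degree then form a local theory. So the homology of a knot is the target of a spectral sequence from one of the three groups in Theorem \ref{thm:main}.
\end{Rem}

Until Section \ref{sec:examples} we fix a local theory $\K$.

\section{Twisted coefficients}\label{sec:weights}

\subsection{Marks and tails}

A \emph{mark} on a diagram is a point away from the crossings, together with a \emph{weight} in $\m$. A \emph{tail of length $j$} at a mark consists of $j$ small unnested circles on the black side of the mark, joined in a chain by $j$ arcs. The chain starts at the mark, and its arcs point away from the mark.

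Let the marks have weights $w=(w_i)$, and let $\mathbf j=(j_i)$ be a vector of lengths. For $I\le I'$, add tails of these lengths to $C(I,I')$ and label every tail circle by $x$. This defines a map $F^{\mathbf j}_{I,I'}$ from the summand at $I$ to the summand at $I'$. We take it to be zero if there are no arcs at all. On the Khovanov vector space tensored with $R$, set
\[
\partial=\sum_{I\le I'}\sum_{\mathbf j}w^{\mathbf j}F^{\mathbf j}_{I,I'} .
\]

\begin{Lem}
The map $\partial$ has $\delta$-degree $-2$, and $\partial^2=0$.
\end{Lem}

\begin{proof}
Each tail circle lowers $\gr$ by one, and each tail arc raises the degree of $F$ by one. This gives the degree.

Apply Condition \ref{ax:dd} to $C(I,I')$ with tails of lengths $\mathbf j$, all labeled $x$. Suppose that $U$ meets some tail in a set which is not an initial segment. Then the non-passive part of $C_U$ has a component made of tail circles alone. If it has another component, the term vanishes by Condition \ref{ax:disc}. Otherwise it is a chain of $l$ arcs joining $l+1$ circles labeled $x$. Its output would be an element with $\gr=-3$ on a single circle, so again the term vanishes.

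If $U$ meets each tail in an initial segment, then surgery along $U$ leaves shorter tails at the same marks, still labeled $x$. These terms add up to the coefficient of $w^{\mathbf j}$ in the $(I,I')$ entry of $\partial^2$.
\end{proof}

We write $\K(D)$ for this complex as well when $D$ is marked. Its reduction modulo $\m$ is the unmarked complex. It has three properties which follow directly from the definitions.

\begin{itemize}
\item The complex of a split diagram is the tensor product of the complexes of its pieces.
\item Let $\gamma$ be an oriented surgery arc on $D$, with result $D_\gamma$. The complex of the diagram with a crossing in place of $\gamma$ is the cone of a triangular chain map $s_\gamma\colon\K(D)\to\K(D_\gamma)$. Adding two crossings shows that the maps of disjoint arcs commute up to triangular homotopy.
\item Suppose that a circle carries the weights $t_1,\dots,t_r$ in order, with black on the left. Then $\partial x=0$ and $\partial 1=\Phi(t_1,\dots,t_r)\,x$. Here $\Phi$ is a cyclically invariant power series over $k$ with linear term $\sum t_i$.
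\end{itemize}

\subsection{The formal group}

Call a word $(t_1,\dots,t_r)$ of weights \emph{null} if $\Phi(t_1,\dots,t_r)=0$.

\begin{Lem}\label{lem:insert}
Inserting a null word of marks along a strand changes $\K(D)$ by a triangular isomorphism.
\end{Lem}

\begin{proof}
Put the marks on a small circle next to the strand, and join the circle to the strand by an arc $\gamma$. The label $1$ on the small circle is a cycle, so $a\mapsto s_\gamma(a\otimes1)$ is a triangular chain map. Its diagonal blocks are the identity modulo $\m$, so it is an isomorphism.
\end{proof}

We call this map an \emph{insertion}. Its diagonal block at a resolution depends only on that marked resolution. Insertions at different places commute up to homotopy.

\begin{Prop}\label{prop:group}
There is a commutative formal group law $\oplus$ over $k$ such that adjacent marks of weights $s$ and $t$ can be replaced by one mark of weight $s\oplus t$, using insertions and their inverses. The series $\Phi(t_1,\dots,t_r)$ is a unit multiple of $t_1\oplus\dots\oplus t_r$.
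\end{Prop}

\begin{proof}
Call two words equivalent if they differ by inserting and deleting null words. By Lemma \ref{lem:insert}, such a change multiplies $\Phi$ by a unit.

Let $\bar t$ be the unique solution of $\Phi(t,\bar t)=0$. Let $s\oplus t$ be the unique $r$ with $\Phi(s,t,\bar r)=0$. Then $(s,t)\sim(s,t,\bar r,r)\sim(r)$. If $(r)\sim(r')$, then $(r',\bar r)$ is null, and so $r=r'$. It follows that $\oplus$ is associative, with identity $0$ and inverse $\ominus t=\bar t$. A one-dimensional formal group law over a field is commutative \cite{Lazard}. The last statement holds because $\Phi(t)$ is a unit multiple of $t$.
\end{proof}

From now on, the weight of a set of marks means the sum of their weights under $\oplus$.

\subsection{Moving weights near a crossing}

Draw a crossing so that the arc $\gamma$ of its $0$-resolution is horizontal. Let $D^L$ be obtained from $D$ by adding marks $w$ at the upper left and $\ominus w$ at the lower left of the crossing. Define $D^R$ in the same way on the right. The orientations of $\gamma$ in $D^L$ and $D^R$ may differ.

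\begin{Lem}\label{lem:turn}
There is a triangular isomorphism $\K(D^L)\cong\K(D^R)$. Its diagonal blocks depend on the other crossings only through their resolutions.
\end{Lem}

\begin{proof}
In the $0$-resolution, put a small circle in the middle of $\gamma$, with $w$ on its top and $\ominus w$ on its bottom. This cuts $\gamma$ into arcs $\gamma_L$ and $\gamma_R$, which we may orient independently. As in Lemma \ref{lem:insert}, the maps $\iota_L=s_{\gamma_L}(-\otimes1)$ and $\iota_R=s_{\gamma_R}(-\otimes1)$ are triangular isomorphisms. After surgery along $\gamma_L$, the arc $\gamma_R$ is the crossing arc of $D^L$, and similarly with left and right exchanged. So $\K(D^L)$ and $\K(D^R)$ are the cones of $s_{\gamma_R}$ and $s_{\gamma_L}$. The homotopy $s_{\gamma_R}\iota_L\simeq s_{\gamma_L}\iota_R$ gives an isomorphism of cones whose diagonal blocks come from $\iota_R\iota_L^{-1}$ and the identity.
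\end{proof}

The next move is not triangular. It generalizes the one used in \cite{Jaeger}.

\begin{Lem}\label{lem:slide}
Choose a crossing of a marked diagram and one of its two strands. There are series $t'=t+O(t^2)$ and $t''=O(t^2)$, with $t\oplus t'\oplus t''=0$, which have the following property. Add marks $t$ and $t'$ to the chosen strand, one on each side of the crossing, and add a mark $t''$ to the other strand. Then the graded homotopy type of $\K(D)$ is unchanged.
\end{Lem}

\begin{proof}
We treat the overstrand; the other case is the same. Let $Y$ be the two-crossing diagram of a circle $O$ lying over a circle $U$. Put independent weights $t,t'$ on the two edges of $O$, and $t''$ on the outer edge of $U$.

The Khovanov homology of $Y$ is $V\otimes V$, in homological degree zero. So this is also the homology of the unmarked complex, and the marked complex is homotopy equivalent to one of the form $R\to R^2\to R$. The linear part of its differential is given by multiplication by $x$ at the three marks. The first map is therefore $(t+t',\,t'')$ modulo $\m^2$.

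Solve for $t'$ and $t''$ so that this map vanishes. We obtain a cycle $z$ over $k[[t]]$ which reduces to the top class $1\otimes1$. This cycle is nonzero in homology over $k((t))$. Hence $t\oplus t'\oplus t''=0$, since otherwise every resolution would contain a circle of nonzero weight and would be acyclic. Also choose a cocycle $\epsilon$ on the unmarked complex of $Y$ which is dual to the bottom class $x\otimes x$.

Now place the marked copy of $Y$ in a region next to the crossing, and apply the following maps.
\begin{enumerate}
\item Tensor with $z$.
\item Merge $U$ into the understrand. Then $O$ lies over the understrand, beside the original crossing.
\item Attach two saddles between $O$ and the overstrand, one on each side of the understrand, with the marks on the far side of both. The overstrand now follows the far side of $O$, and an unmarked circle is left over the understrand.
\item Split off this circle together with a loop of the understrand, forming an unmarked copy of $Y$, and apply $\epsilon$.
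\end{enumerate}
The composite $\Psi$ is a homogeneous chain map from $\K(D)$ to the complex of $D$ with the three new marks.

Modulo $\m$, we may replace $z$ and $\epsilon$ by homologous representatives which respect the homological filtration. Then $\Psi$ is filtered. On Khovanov homology it induces the map of a movie in which each birth cancels a merge and each death cancels a split. That cobordism is isotopic to a product, so the induced map is an isomorphism by the functoriality of Khovanov homology \cite{BN}. Thus the cone of $\Psi$ is acyclic modulo $\m$. It is a finite complex of free $R$-modules, so it is contractible.
\end{proof}

\begin{Cor}\label{cor:knot}
Let $D$ be a knot diagram with $l\geq1$ crossings. Mark its $2l$ edges with weights $w_i$ in the ring $R_0=k[[w_1,\dots,w_{2l}]]/(\bigoplus w_i)$. The marked complex is homotopy equivalent to the unmarked complex tensored with $R_0$.
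\end{Cor}

\begin{proof}
Number the edges in order along the knot. Starting with no marks, apply Lemma \ref{lem:slide} with a new variable $t_i$ at the passage from edge $i$ to edge $i+1$, for each $i<2l$. Then combine the marks on each edge. The total weight is zero. The weight of edge $i$ has linear term $t_{i-1}+t_i$, where $t_0=t_{2l}=0$. These weights therefore identify $R_0$ with $k[[t_1,\dots,t_{2l-1}]]$.
\end{proof}

\section{Spanning trees}\label{sec:trees}

\subsection{The tree complex}

A connected projection is the medial projection of a connected plane graph $\Gamma$ whose vertices are the black regions. Its resolutions correspond to sets of edges of $\Gamma$, and those with one circle correspond to spanning trees. A \emph{signing} divides the edges into $\Gamma_+$ and $\Gamma_-$. It makes the projection into a diagram in which the edges of $\Gamma_+$ are absent from the $0$-resolution and those of $\Gamma_-$ are present. We orient both possible surgery arcs at each edge, so that all signings can be considered at once.

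Mark the projection with total weight zero. Let $T$ and $T'=T-e+f$ be adjacent spanning trees. The circle of $T$, with its arcs at $e$ and $f$, determines a square of complexes with corners $T$, $T-e$, $T+f$ and $T'$. The middle corners have two circles each, of weights $u,\ominus u$ and $v,\ominus v$. We assume that for every such pair of trees the linear terms of $u$ and $v$ are linearly independent.

Over $K=\Frac R$ the middle corners are acyclic. Canceling them leaves a map $V\otimes K\to V\otimes K$ which preserves $\gr$. Let $c(T,T')$ be its eigenvalue on $x$. A path through a middle corner splits $x$ into a unit times $x\otimes x$, inverts the differential $1\otimes x\mapsto\Phi\,x\otimes x$, and merges. Therefore
\begin{equation}\label{eq:form}
c(T,T')=a+\frac{b}{u}+\frac{b'}{v},\qquad a\in R,\quad b,b'\in1+\m .
\end{equation}
In particular $uv\,c(T,T')$ has linear term $u+v$, so it is a prime element of $R$.

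For any signing, the spectral sequence of the cube over $K$ has one copy of $V$ for each spanning tree. Its differential $d_2$ acts on the generators $x$ by the coefficients $c$. Given trees $T$ and $T''$ at distance two, choose a signing for which $T<T''$. Then $d_2^2=0$ gives
\begin{equation}\label{eq:quad}
\sum_{T'}c(T,T')\,c(T',T'')=0,
\end{equation}
where $T'$ runs over the common neighbors of $T$ and $T''$.

For a signed graph, the \emph{tree complex} $\T$ is the $K$-vector space on the spanning trees, graded by $n_+-|I|$, with differential
\[
T\longmapsto\sum_{e\in\Gamma_-,\ f\in\Gamma_+}c(T,T-e+f)\,(T-e+f).
\]

\begin{Prop}\label{prop:tree}
Let $D$ be a knot diagram, and form $\T$ using the marking of Corollary \ref{cor:knot}. Then the homology of the unmarked complex $\K(D)$ has the same graded dimension as $V\otimes H(\T)$.
\end{Prop}

\begin{proof}
Give the edges independent weights $w_i$, and let $\sigma=\bigoplus w_i$. Localize $k[[w]]$ at the prime $(\sigma)$ to get a discrete valuation ring $\cO$ with residue field $K=\Frac R_0$.

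In a resolution with several circles, each circle has weight a unit in $\cO$, so the resolution is acyclic. A resolution with one circle has homology $K\cdot x$. The $\delta$-grading of this generator is a constant minus $|I|$. So the only differential in the spectral sequence is $d_2$, which is the differential of $\T$, and each $\delta$-grading occupies a single filtration level. Hence the homology over $\cO$ is $H(\T)$ as an $\cO$-module, with a shift of $-1$. In particular it is killed by $\sigma$.

By the universal coefficient theorem, the homology over $K$ is $V\otimes H(\T)$. Now apply Corollary \ref{cor:knot}.
\end{proof}

\subsection{Changing the marking}

The \emph{weight} of a vertex or face of $\Gamma$ is the weight of the marks on the boundary of the corresponding black or white region. Two systems of coefficients $c,c'$ are \emph{gauge equivalent} if there are nonzero scalars $h(T)$ and $\nu_e$ with
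\[
c'(T,T')=\nu_e\,\frac{h(T')}{h(T)}\,c(T,T')\qquad\text{whenever } T'=T-e+f.
\]
Gauge equivalent systems give isomorphic tree complexes for every signing: rescale $T$ by $h(T)\prod_{e\in\Gamma_-\setminus T}\nu_e$.

\begin{Lem}\label{lem:gauge}
Two markings with the same vertex and face weights give gauge equivalent coefficients, for any orientations of the arcs. The scalars may be taken to be units of $R$.
\end{Lem}

\begin{proof}
After combining marks, a marking is a $1$-chain, with coefficients in $(\m,\oplus)$, on the graph which joins each vertex of $\Gamma$ to the adjacent faces. Its boundary records the vertex and face weights. The move of Lemma \ref{lem:turn} adds a multiple of the boundary of the quadrilateral around an edge of $\Gamma$. Since $H_1(S^2)=0$, the two markings are related by such moves and by insertions. The case $w=0$ of that move changes the orientation of an arc.

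A triangular isomorphism multiplies the generator $x$ at each tree $T$ by a unit $h(T)$, and it commutes with $d_2$. For an insertion, $h$ is independent of the signing, so we get a gauge equivalence with all $\nu_e=1$.

For the move at an edge $e$ there are two functions $h^+$ and $h^-$, according to the sign of $e$. (The two versions of the move differ by a quarter turn. Up to insertions they relate the same two markings.) The function $h^+$ compares the coefficients of all exchanges which do not remove $e$, and $h^-$ compares those of all exchanges which do not add $e$. The trees containing $e$ are connected by exchanges not involving $e$, and so are the trees avoiding $e$. Therefore $h^-/h^+$ is constant on each of these two sets. Take $h=h^+$, and let $\nu_e$ be the appropriate ratio of the two constants.
\end{proof}

We will use the following \emph{generic weights}. Direct the edges of $\Gamma$, and take variables $a_v$ for the vertices and $p_e$ for the edges, with the single relation $\bigoplus a_v=0$. Give the vertex $v$ weight $a_v$. Let each edge contribute $p_e$ to the weight of the face on its left and $\ominus p_e$ to the face on its right.

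Any vertex and face weights with total zero are realized by some marking. Both the generic weights and the marking of Corollary \ref{cor:knot} arise from the universal such choice by an injective change of rings. By Lemma \ref{lem:gauge}, Proposition \ref{prop:tree} therefore holds for generic weights as well.

\section{The cubic of a local theory}\label{sec:cubic}

\subsection{A three-term identity}

Fix a root vertex of $\Gamma$. A \emph{$2$-forest} is a spanning forest $A$ with two components. Let $u_A$ be the weight of the vertices in the component not containing the root, and choose a base vertex in that component. If an edge $e$ joins the two components, its \emph{position} $p_e^A$ is the signed $\oplus$-sum of the variables $p$ along the path in $A+e$ from the root to the base vertex.

\begin{Prop}\label{prop:kernel}
There are functions $S_u(p,q)$ and $g_{u,u'}(p)$ of the form \eqref{eq:form}, with denominators $u,\ p\ominus q$ and $u\ominus u',\ p$ respectively, which have the following properties.
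\begin{enumerate}
\item For every $2$-forest $A$ of a graph with generic weights, there are units $\lambda_e,\mu_f$ with
\[
c(A+e,A+f)=\lambda_e\,S_{u_A}(p^A_e,p^A_f)\,\mu_f .
\]
\item Writing $g=g_{u,u'}$, we have
\begin{equation}\label{eq:fay}
S_u(p,q)\,g(q)+g(p)\,S_{u'}(p,q)=S_u(p,0)\,S_{u'}(0,q).
\end{equation}
\item $S_u(p,q)$ is a unit multiple of $S_u(p\ominus q,0)$, and $g_{u,u'}(p)$ is a unit multiple of $S_{u'\ominus u}(0,p)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Consider the graph with vertices $0,1$ and edges $e_1,\dots,e_n$ from $0$ to $1$, listed from left to right, with the arcs of all edges oriented alike. Its \emph{standard marking} has $p_i$ just to the left of the head of $e_i$ and $\ominus p_i$ just to the right. It also has $u$ at vertex $1$ and $\ominus u$ at vertex $0$, both in the outer face.

When $e_j$ is absent, its two marks form a null word. At the tree $e_i$, take as generator the image of $x$ under the insertions of these words for all $j\ne i$. The order of insertion is irrelevant, because insertions commute up to homotopy and this circle has zero differential. Insertions are chain maps, so with these generators the coefficient from $e_i$ to $e_j$ is the same as in the graph with only those two edges. Call it $S^+_u(p_i,p_j)$ if $i<j$, and $S^-_u(p_i,p_j)$ if $i>j$.

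Next consider two edges $e,f$ from $0$ to $1$, in either order, with standard marks $p$ and $q$. To their right put an unmarked path from $0$ to $1$ through a third vertex $2$, with edges $\beta=02$ and $\gamma=21$. In the outer face put the weights $\ominus u'$, $u$ and $u'\ominus u$ at the vertices $0$, $1$ and $2$.

Contracting $\beta$ and combining two outer marks gives the standard marking on $e,f,\gamma$, with parameters $u$ and $p,q,0$. Contracting $\gamma$ gives the standard marking on $e,f,\beta$, with parameters $u'$ and $p,q,0$. Use the resulting generators at the trees $e\beta,f\beta$ and $e\gamma,f\gamma$. The tree $\beta\gamma$ receives two generators, which differ by a unit $\kappa(u,u')$.

The insertion of the marks of $f$ commutes with all the other maps involved. So the coefficient from $e\beta$ to $e\gamma$ is a function of $u,u',p$ alone, whichever side $f$ is on. The coefficient from $f\beta$ to $f\gamma$ is the same function of $u,u',q$. Let $g$ be this function, rescaled to absorb $\kappa$. Equation \eqref{eq:quad} for the trees $e\beta$ and $f\gamma$ reads
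\[
S^\pm_u(p,q)\,g(q)+g(p)\,S^\pm_{u'}(p,q)=S^+_u(p,0)\,S^-_{u'}(0,q),
\]
with the sign determined by the order of $e$ and $f$.

The difference $N_u=S_u^+-S_u^-$ therefore satisfies $N_u(p,q)g(q)=g(p)N_{u'}(p,q)$. The numerator of $g(p)$ is a prime with linear term $u+u'+p$. It does not divide the numerator of $g(q)$ or any of the denominators. It also divides no nonzero series in $u,p,q$ alone. Hence $N=0$. Put $S=S^\pm$. This proves (2).

For (1), contract $A$ and delete the edges which do not join its components. The coefficients in question do not change. The resulting graph has the same vertex and face weights as the standard marking with parameters $u_A$ and $p_e^A$, so Lemma \ref{lem:gauge} applies. Both claims in (3) follow from that lemma in the same way. For the second, contract $e$ in the graph with three vertices.
\end{proof}

\subsection{Recovering the curve}

Let $E$ be a Weierstrass cubic, possibly singular, with coordinates $X,Y$ and origin $o$. Its smooth points form a group. Define
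\[
z(p,q)=\frac{Y(p)-Y(-q)}{X(p)-X(q)},\qquad Z_Q(p,q)=z(p,q)-z(p,Q).
\]
The divisor of $Z_Q(p,q)$ is
\begin{equation}\label{eq:div}
\begin{aligned}
&(o)+(q+Q)-(q)-(Q)&&\text{as a function of }p,\\
&(Q)+(p-Q)-(p)-(o)&&\text{as a function of }q.
\end{aligned}
\end{equation}
A change of Weierstrass coordinates multiplies $Z$ by a constant.

\begin{Thm}\label{thm:curve}
There are a Weierstrass cubic $E$ over $k$, an identification of $\oplus$ with the formal group of $E$, and an automorphism $\theta$ of this formal group, such that
\[
S_u(p,q)=\alpha(u,p)\,Z_{\theta(u)}(p,q)\,\beta(u,q)
\]
for some nonzero $\alpha\in\Frac k[[u,p]]$ and $\beta\in\Frac k[[u,q]]$.
\end{Thm}

\begin{proof}
\emph{Step 1: a ring of Laurent series.} Expand $S_u(p,q)=\sum_{n\geq0}m_n(p)q^n$. By \eqref{eq:form}, the series $m_n$ lies in $k[[u,p]][u^{-1},p^{-1}]$ and has a pole of order exactly $n+1$ in $p$. Its part of lowest total degree is $u^{-1}+p^{-1}$ for $n=0$, and $p^{-n-1}$ for $n>0$.

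Let $L=\Frac k[[u,u',u'']]$, and let $M_u\subset L((p))$ be the $L$-span of the $m_n$. Every nonzero element of $M_u$ has a pole. Set
\[
B_u=\{f\in L((p)) : fM_u\subset M_u\}.
\]
Expanding \eqref{eq:fay} in powers of $q$ shows that $g_{u,u'}M_{u'}\subset M_u$. Hence the products
\[
g_{u,u'}\,g_{u',u}\qquad\text{and}\qquad g_{u,u'}\,g_{u',u''}\,g_{u'',u}
\]
lie in both $B_u$ and $B_{u'}$. Their poles have orders $2$ and $3$.

An element of $B_u$ without a pole is constant. Otherwise, after subtracting its constant term, multiplying $m_0$ by it would give a nonzero element of $M_u$ without a pole.

No element of $B_u$ has a simple pole. If one did, then $m_1/m_0$ would lie in $B_u$, and $m_1^2$ would be a linear combination of $m_0^2$, $m_0m_1$ and $m_0m_2$. We could take the coefficients in $k((u))$ and pass to parts of lowest total degree. But those four parts are linearly independent over $k(u)$, since $u^{-1}+p^{-1}$ does not divide $p^{-4}$ in $k(u)[p^{-1}]$.

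So $B_u$ has a basis with pole orders $0,2,3,4,\dots$. It is generated by the two products above, and therefore $B_u=B_{u'}$.

\emph{Step 2: the cubic.} The ring $B_u$ contains unique elements
\[
X=p^{-2}+\cdots,\qquad Y=p^{-3}+\cdots
\]
with no constant terms, such that $Y$ has no $p^{-2}$ term. They are combinations of $m_j/m_0$ for $j\le3$, determined by linear equations over $k((u))$. So their coefficients lie in $k((u))$. By symmetry the coefficients also lie in $k((u'))$, hence in $k$.

Canceling poles in $Y^2-X^3$ gives a Weierstrass equation over $k$. Thus $k[X,Y]$ is the ring of functions on $E\setminus\{o\}$ for a Weierstrass cubic $E$, and $p$ is a formal coordinate at $o$.

\emph{Step 3: the module.} Take spans over $k((u))$ for now, and write $B=k((u))[X,Y]$. Comparing pole orders shows that $M_u/Bm_0$ is one-dimensional, spanned by $m_1$. Let $\mathfrak p\subset B$ be its annihilator.

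Let $p=\theta(u)=u+O(u^2)$ be the zero of the numerator of $m_0$. We may substitute this value in any element of $k[[u,p]][u^{-1},p^{-1}]$, and $m_1(\theta(u))\ne0$. For $f\in\mathfrak p$ we have $fm_1\in Bm_0$, and hence $f(\theta(u))=0$. So $\mathfrak p$ is the ideal of the smooth point $Q=\theta(u)$ of $E$, and $M_u=m_0\,\mathfrak p^{-1}$.

\emph{Step 4: the kernel.} The expansion of $z(p,q)$ in $q$ has coefficients in $k[X,Y]$. So the expansion of $m_0(p)Z_Q(p,q)$ has coefficients in $M_u$. This function lies in
\[
(p-q)^{-1}\,k((u))[[p,q]][q^{-1}],
\]
because the zero of $Z_Q$ at $p=o$ cancels the pole of $m_0$. It does have a pole along $p=q$. The function $S_u$ has the same three properties.

Let $\beta$ be the ratio of their residues along $p=q$. The expansion of $S_u-m_0Z_Q\beta$ in $q$ has coefficients which lie in $M_u$ and have no pole. They vanish, which proves the formula with $\alpha=m_0$.

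\emph{Step 5: the group laws.} By this formula and \eqref{eq:div}, the numerator of $S_u(p,q)$ vanishes along $p=q+\theta(u)$, with the sum taken in $E$. By Proposition \ref{prop:kernel}(3), it vanishes along $p=q\oplus\theta(u)$. The series $\theta$ is invertible, so $\oplus$ is the formal group law of $E$.

Finally, put $Q'=\theta(u')$, and let $m_0'$ and $\mathfrak p'$ be defined using $u'$. The inclusion $g_{u,u'}M_{u'}\subset M_u$ shows that $g_{u,u'}m_0'/m_0$ lies in $\mathfrak p'\mathfrak p^{-1}$. This function has a simple pole at $o$, so its divisor is $(Q')+(Q-Q')-(Q)-(o)$. Thus the numerator of $g_{u,u'}(p)$ vanishes along $p=\theta(u)\ominus\theta(u')$. By Proposition \ref{prop:kernel}(3) it vanishes along $p=\ominus\theta(u'\ominus u)$. Therefore $\theta$ is a homomorphism.
\end{proof}

We call the curve constructed in Step 2 the \emph{cubic of $\K$}.

\subsection{The cubic determines the homology}

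Regard the variables $p_e$ and $Q_v=\theta(a_v)$ as formal points of $E$. They are independent apart from the relation $\sum Q_v=0$, and the fraction field $K$ of their power series ring depends only on $E$ and $\Gamma$. For a $2$-forest $A$, let $Q_A$ be the sum of the $Q_v$ over the component not containing the root.

\begin{Def}
A \emph{system of type $E$} on $\Gamma$ is a function $c$ from ordered pairs of adjacent spanning trees to $K^\times$ which satisfies \eqref{eq:quad}, and such that for every $2$-forest $A$ there are scalars $\lambda_e,\mu_f$ with
\[
c(A+e,A+f)=\lambda_e\,Z_{Q_A}(p_e^A,p_f^A)\,\mu_f .
\]
\end{Def}

By Proposition \ref{prop:kernel} and Theorem \ref{thm:curve}, the coefficients of $\K$ form a system of type $E$. Let $\Gamma^{(4)}$ be obtained from $\Gamma$ by replacing each edge with a \emph{bundle} of four parallel edges.

\begin{Prop}\label{prop:rigid}
Any two systems of type $E$ on $\Gamma^{(4)}$ are gauge equivalent.
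\end{Prop}

\begin{proof}
Let the systems be $c$ and $\rho c$. For each $2$-forest $A$ we may write $\rho(A+e,A+f)=\lambda_e\mu_f$. At least four edges join the components of $A$, so the product $\nu_A(e)=\lambda_e\mu_e$ is well defined. We first show that it does not depend on $A$.

The $2$-forests for which $A+e$ is a tree are the spanning trees of $\Gamma^{(4)}/e$, and these are connected by exchanges. So it suffices to compare $A$ with $A'=A-\beta+\gamma$. Let $\lambda',\mu'$ be the scalars for $A'$. For distinct edges $e,f$ in the given bundle, equation \eqref{eq:quad} for $A+e$ and $A'+f$ has the form $\tau_1+\tau_2=\tau_3$, where
\begin{align*}
\tau_1&=c(A+e,A+f)\,c(A+f,A'+f),\\
\tau_2&=c(A+e,A'+e)\,c(A'+e,A'+f).
\end{align*}
Here $\tau_3$ is the term through $A+\gamma$ if that is a tree, and is zero otherwise. Put $r_e=\rho(A+e,A'+e)$. The same equation for $\rho c$, divided by $\lambda_e\mu_f'$, is
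\[
x_f\tau_1+y_e\tau_2=\zeta\tau_3,\qquad x_f=r_f\mu_f/\mu'_f,\quad y_e=r_e\lambda'_e/\lambda_e ,
\]
where $\zeta=\mu_\gamma\lambda'_\beta$ when $A+\gamma$ is a tree.

If $\tau_3=0$, then $x_f=y_e$ for all $e\ne f$, so all the $x_f$ and $y_e$ are equal.

If $A+\gamma$ is a tree, then $(x_f-\zeta)\tau_1=(y_e-\zeta)\tau_2$ for all $e\ne f$. Either all the $x_f$ and $y_e$ equal $\zeta$, or none does. In the second case, $c(A+e,A+f)/c(A'+e,A'+f)$ is a function of $e$ times a function of $f$. Then the cross-ratio
\[
\frac{c(A+e_1,A+e_3)\,c(A+e_2,A+e_4)}{c(A+e_1,A+e_4)\,c(A+e_2,A+e_3)}
\]
of the four edges of the bundle is the same for $A$ and $A'$. By \eqref{eq:div}, the cross-ratio for $A$ vanishes along the divisor $p^A_{e_1}=p^A_{e_3}+Q_A$. The one for $A'$ does not, because $A$ and $A'$ partition the vertices differently. So the second case is impossible.

In all cases, the product of $\rho$ is the same along each of the two or three paths from $A+e$ to $A'+f$. Moreover $x_e=y_e$, which says that $\nu_A(e)=\nu_{A'}(e)$. Call this common value $\nu_e$.

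Divide $\rho(T,T-e+f)$ by $\nu_e$. This preserves the equalities just proved, and now $\rho(A+e,A+f)=\mu_f/\mu_e$. So $\rho$ is a multiplicative $1$-cochain on the exchange graph of spanning trees. By Maurer's homotopy theorem \cite[Theorem 5.1]{Maurer}, the exchange graph of a matroid becomes simply connected when its triangles and squares are filled in. We check that $\rho$ is closed on these.

A triangle has the form $\{A+e,A+f,A+f'\}$ or the form $\{A+f,A+\gamma,A'+f\}$. The first kind is immediate. For the second, choose $e\ne f$ in the bundle of $f$. Compare the paths from $A+e$ to $A'+f$ through $A+f$ and through $A+\gamma$, and use the triangle $\{A+e,A+f,A+\gamma\}$.

In a graph, two spanning trees at distance two have two or three common neighbors. If they have two, then \eqref{eq:quad} for $c$ and $\rho c$ shows that $\rho$ is closed on the square. If they have three, then one is adjacent to the other two, and the squares are unions of triangles. Therefore $\rho(T,T')=h(T')/h(T)$ for some $h$.
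\end{proof}

\begin{Cor}\label{cor:same}
If the cubics of two local theories become isomorphic over an extension of $k$, then the two theories have isomorphic $\delta$-graded homology on every knot diagram.
\end{Cor}

\begin{proof}
Extend scalars and identify the cubics. By Proposition \ref{prop:rigid}, the coefficients of the two theories on $\Gamma^{(4)}$ are gauge equivalent. Restrict to the trees in one copy of $\Gamma$. This gives the coefficients of the two theories on $\Gamma$ with generic weights. The tree complexes are therefore isomorphic, and Proposition \ref{prop:tree} applies.
\end{proof}

\section{Link homologies and their cubics}\label{sec:examples}

Over an algebraically closed field there is one cuspidal and one nodal Weierstrass cubic, up to isomorphism. By Corollary \ref{cor:same}, the first two parts of Theorem \ref{thm:main} follow once we identify the cubics of Khovanov's and Szab\'o's theories.

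\subsection{Khovanov homology}

\begin{Prop}
The cubic of Khovanov homology is cuspidal.
\end{Prop}

\begin{proof}
Only configurations with one arc contribute. So $\Phi=\sum t_i$, insertions are the identity, and $S_u(p,q)=u^{-1}+(p+q)^{-1}$. The space $M_u$ is spanned by $u^{-1}+p^{-1}$ and the powers $p^{-n}$ for $n\ge2$. It is preserved by $X=p^{-2}$ and $Y=p^{-3}$, which satisfy $Y^2=X^3$.
\end{proof}

\subsection{Szab\'o's geometric homology}

\begin{Prop}
The cubic of Szab\'o's theory is nodal.
\end{Prop}

\begin{proof}
We use the list of contributing configurations in \cite[Sections 3 and 4]{Szabo}. Among those with at least two arcs, only the ones of type $E$ have a starting circle which meets just one arc. In that type the neighboring circle is the central one, and it must be labeled $1$. So tails of length at least two never contribute. The twisted differential and the insertion maps are therefore polynomial in the weights.

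Any set of tails of length one on a single circle is of type $E$, so $\Phi=\prod(1+t_i)-1$. Thus $\oplus$ is the multiplicative formal group, and $\ominus t$ is a rational function of $t$. It follows that $S_u(p,q)$ is a rational function of $u,p,q$.

By Step 3 of Theorem \ref{thm:curve}, the function field of the cubic over $k((u))$ is generated by the ratios $m_n/m_0$. These lie in $k((u))(p)$. By L\"uroth's theorem the cubic is rational, hence singular. Its formal group is not additive, so the singularity is a node.
\end{proof}

The same proof applies to the mirror image of Szab\'o's rules, which is a different local theory. So the two versions of his construction have the same homology on knots.

\subsection{Smooth cubics}

\begin{Prop}
If the cubic $E$ of $\K$ is smooth, then for a diagram of a knot $J$ the homology $H(\T)$ has dimension $\det J$ and lies in a single grading.
\end{Prop}

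\begin{proof}
We construct a system of type $E$ whose homology can be computed. For a graph $\Gamma$, let $\mathcal A$ be the product over $K$ of one copy of $E$ for each non-root vertex. Write $y_v$ for the coordinates, and put $y_v=o$ at the root. For an edge $e$ from $v$ to $v'$, let $D_e\subset\mathcal A$ be the divisor $y_{v'}-y_v=p_e$. Fix a trivialization of its normal bundle. Let
\[
\cL=\bigotimes_v y_v^*\,\cO_E\big((o)-(Q_v)\big),
\]
with the product over the non-root vertices.

For a set $U$ of edges, put $D_U=\bigcap_{e\in U}D_e$. If $U$ contains a cycle, then $D_U$ is empty. If $U$ is a forest, then the intersection is transverse, and it is a product of one copy of $E$ for each component not containing the root. On each factor $\cL$ restricts to a nontrivial line bundle of degree zero. So $H^*(D_U,\cL)=0$ unless $U$ is a spanning tree, in which case $D_U$ is a point. Choose a basis for the fiber of $\cL$ at each of these points.

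Given a signing, consider the complex of sheaves
\[
\cL\Big(\sum_{e\in\Gamma_-}D_e\Big)\otimes\bigotimes_{f\in\Gamma_+}\big[\cO\to\cO_{D_f}\big]\ \simeq\ \cL\Big(\sum_{e\in\Gamma_-}D_e-\sum_{f\in\Gamma_+}D_f\Big).
\]
Filter each $\cO(D_e)$ by its subsheaf $\cO$, and each two-term complex by its second term. This gives a filtration indexed by the cube of resolutions. The graded piece at $U$ is $\cL|_{D_U}$ in degree $|U\cap\Gamma_+|$.

The associated spectral sequence has one generator for each spanning tree $T$. Its filtration level is $2|T\cap\Gamma_+|$ plus a constant, so the only differential is $d_2$.

The entry of $d_2$ from $A+e$ to $A+f$ is computed on the curve $D_A\cong E$. There $\cL$ is isomorphic to $\cO((o)-(Q_A))$, and the two trees are the points $p_e^A$ and $p_f^A$. One takes the unique section with a simple pole and prescribed residue at $p_e^A$, and evaluates it at $p_f^A$. By \eqref{eq:div}, this section is a multiple of $Z_{Q_A}(p^A_e,-)$. The entry does not otherwise depend on the signing. So these entries satisfy \eqref{eq:quad} and form a system of type $E$.

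This construction is compatible with passing from $\Gamma^{(4)}$ to $\Gamma$. By Proposition \ref{prop:rigid}, $H(\T)$ is therefore the cohomology of the line bundle displayed above, up to an affine change of grading. The homomorphism $\mathcal A\to\mathcal A^\vee\cong\mathcal A$ attached to this line bundle is given by the reduced signed Laplacian of $\Gamma$. Up to sign this is the Goeritz matrix, whose determinant is $\pm\det J\ne0$. By the Riemann--Roch and vanishing theorems for abelian varieties \cite[Section 16]{Mumford}, the line bundle has exactly one nonzero cohomology group, and its dimension is $\det J$.
\end{proof}

Together with Proposition \ref{prop:tree}, this completes the proof of Theorem \ref{thm:main}. (For a diagram without crossings, all three groups are $V$.)

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
The Khovanov homology of $T(3,7)$ in characteristic two has dimension $18$. Its Szab\'o homology has dimension $6$ by the computations in \cite{Seed}. Its determinant is $1$. So the three cases of Theorem \ref{thm:main} give the distinct dimensions $18$, $6$ and $2$.
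\end{proof}

\begin{thebibliography}{99}

\bibitem{BHL} J.~Baldwin, M.~Hedden and A.~Lobb, \emph{On the functoriality of Khovanov-Floer theories}, Adv. Math. 345 (2019).

\bibitem{BL} J.~Baldwin and A.~Levine, \emph{A combinatorial spanning tree model for knot Floer homology}, Adv. Math. 231 (2012).

\bibitem{BN} D.~Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005).

\bibitem{Bloom} J.~Bloom, \emph{A link surgery spectral sequence in monopole Floer homology}, Adv. Math. 226 (2011).

\bibitem{Daemi} A.~Daemi, \emph{Abelian gauge theory, knots and odd Khovanov homology}, arXiv:1508.07650.

\bibitem{Jaeger} T.~Jaeger, \emph{A remark on Roberts' totally twisted Khovanov homology}, J. Knot Theory Ramifications 22 (2013).

\bibitem{KhFrob} M.~Khovanov, \emph{Link homology and Frobenius extensions}, Fund. Math. 190 (2006).

\bibitem{Kr} I.~Krichever, \emph{Integration of nonlinear equations by the methods of algebraic geometry}, Funct. Anal. Appl. 11 (1977).

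\bibitem{KK} D.~Kriz and I.~Kriz, \emph{A spanning tree cohomology theory for links}, Adv. Math. 255 (2014).

\bibitem{KM} P.~Kronheimer and T.~Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. IH\'ES 113 (2011).

\bibitem{Lazard} M.~Lazard, \emph{La non-existence des groupes de Lie formels non ab\'eliens \`a un param\`etre}, C. R. Acad. Sci. Paris 239 (1954).

\bibitem{LP} Y.~Lekili and T.~Perutz, \emph{Arithmetic mirror symmetry for the 2-torus}, arXiv:1211.4632.

\bibitem{Maurer} S.~Maurer, \emph{Matroid basis graphs I}, J. Combin. Theory Ser. B 14 (1973).

\bibitem{Mumford} D.~Mumford, \emph{Abelian Varieties}, Oxford University Press, 1970.

\bibitem{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On the Heegaard Floer homology of branched double-covers}, Adv. Math. 194 (2005).

\bibitem{Pol} A.~Polishchuk, \emph{Classical Yang--Baxter equation and the $A_\infty$-constraint}, Adv. Math. 168 (2002).

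\bibitem{Roberts} L.~Roberts, \emph{Totally twisted Khovanov homology}, Geom. Topol. 19 (2015).

\bibitem{Saltz} A.~Saltz, \emph{Strong Khovanov-Floer theories and functoriality}, arXiv:1712.08272.

\bibitem{Seed} C.~Seed, \emph{Computations of Szab\'o's geometric spectral sequence in Khovanov homology}, arXiv:1110.0735.

\bibitem{Szabo} Z.~Szab\'o, \emph{A geometric spectral sequence in Khovanov homology}, J. Topol. 8 (2015).

\end{thebibliography}
\end{document}
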